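\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title[Round points for high powers of the mean curvature]{Convex bodies shrink to round points under high powers of the mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E10, 35K93, 52A40, 49Q20}
\keywords{Power mean curvature flow, minimizing movements, convex bodies, isoperimetric ratio}

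\begin{document}

\begin{abstract}
The Almgren--Taylor--Wang scheme with the $\alpha$-th power of the distance as penalization produces the flow $v=-H^p$, where $p=1/\alpha$. We prove that there is $p_0(n)$ such that, for $p\ge p_0$, every convex body in $\R^{n+1}$ evolving in this way becomes smooth and shrinks to a round point. For $n\ge2$ and $p>1$, this conclusion was known only under a pinching condition on the principal curvatures, or for $n=2$ and $p\le5$. We also obtain it for every $p\ge1$ when the initial isoperimetric ratio is less than $e^{c_0(n)p}$. For arbitrary initial bodies, the powers below $p_0$ are not settled here.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. We write $|\cdot|$ and $P$ for volume and perimeter in $\R^{n+1}$, $B_r(x)$ for the closed ball of centre $x$ and radius $r$, and we set $B_r:=B_r(0)$ and $\omega:=|B_1|$. A \emph{convex body} is a compact convex set with nonempty interior. For $p\ge1$ consider the evolution law
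\begin{equation}\label{flow}
v=-H^p\qquad\text{on }\partial K(t),
\end{equation}
where $v$ is the outer normal velocity and $H$ is the sum of the principal curvatures. A smooth uniformly convex body moving by \eqref{flow} contracts to a point in finite time \cite{Sch05}. If $p=1$, it becomes spherical as it does so \cite{Hui}. The work of Schulze \cite{Sch05,Sch06} leaves the following question open.

\begin{problem}\label{prob}
Let $p>1$. Does every convex body evolving by \eqref{flow} converge, after rescaling, to a ball?
\end{problem}

We give a positive answer in every dimension for all $p\ge p_0(n)$, with no assumption on the initial body (Theorem \ref{thm:main}). For the remaining powers we obtain only a conditional result (Theorem \ref{thm:iso}).

The corresponding question has been answered for plane curves \cite{GH,A98} and for powers of the Gauss curvature \cite{A99,AGN,BCD}. In both cases a monotone entropy is available, and none is known for \eqref{flow} when $n\ge 2$ and $p>1$. Schn\"urer and Schulze solved Problem \ref{prob} for $n=2$ and $p\le5$ in the appendix of \cite{Sch06}. The other convergence results of which we are aware \cite{Sch06,A10,AM} require the principal curvatures of the initial body to be pinched at every point, and the condition tightens as $p$ grows. For instance, the ratio allowed in \cite{A10} is $1+\frac2{p-1}$. Spheres are known to be the only uniformly convex closed self-similar solutions \cite{GLM}, but without a monotone quantity this does not determine the asymptotic shape.

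Large powers are thus the worst case for pinching estimates. They turn out to be the best case for the isoperimetric ratio. For nonsmooth bodies we use the weak flow of Bellettini and Kholmatov \cite{BK}, who, following De Giorgi \cite{DG}, replace the distance in the functional of \cite{ATW} by a nonlinear function of it (see also \cite{DGe}). For \eqref{flow} their functional is
\begin{equation}\label{ATW}
\cF(E;K,\tau):=P(E)+\int_{E\Delta K}\Big(\frac{\mathrm{dist}(x,\partial K)}{\tau}\Big)^{\alpha}dx,\qquad \alpha:=\frac1p.
\end{equation}
When $\alpha$ is small the penalization is close to a multiple of the volume removed, so each step of the scheme is close to an isoperimetric problem. For the flow itself, we study the isoperimetric ratio
$$
I(K):=\frac{P(K)^{n+1}}{(n+1)^{n+1}\,\omega\,|K|^n}\ \ge1 .
$$
If $E$ is obtained by moving a smooth $\partial K$ inwards by $\tau\phi$, with $\phi\ge0$, then
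$$
\cF(E;K,\tau)=P(K)-\tau\int_{\partial K}\Big(H\phi-\frac{\phi^{1+\alpha}}{1+\alpha}\Big)+o(\tau).
$$
The optimal choice is $\phi=H^p$. Its optimality is Young's inequality
\begin{equation}\label{competitor}
\int_{\partial K}\Big(H\phi-\frac{\phi^{1+\alpha}}{1+\alpha}\Big)\le\frac{\alpha}{1+\alpha}\int_{\partial K}H^{p+1}\qquad\text{for all }\phi\ge0 .
\end{equation}
We shall use as a competitor in \eqref{competitor} a homothety acting only on a part of the boundary.

\begin{definition}[\textbf{Minimizing movements and round points}]
Given a convex body $K_0$, let $E(\tau,0):=K_0$ and let $E(\tau,k)$ minimize $\cF(\cdot;E(\tau,k-1),\tau)$ among sets of finite perimeter and volume. By \cite{BK}, for each $t\ge 0$ the sets $E(\tau,\lfloor t/\tau\rfloor)$ converge in $L^1$, as $\tau\to0^+$, to a convex set $K(t)$, which we take to be closed. The family $K(\cdot)$ is the \emph{minimizing movement} starting from $K_0$, and $T:=\sup\{t:|K(t)|>0\}$ is its extinction time.

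We say that $K(\cdot)$ \emph{shrinks to a round point} if $K(t)$ is smooth for $t<T$ close to $T$ and, for some $x_T\in\R^{n+1}$,
$$
\frac{K(t)-x_T}{R(t)}\to B_1\quad\text{in $C^\infty$ as $t\nearrow T$},\qquad R(t):=\big((p+1)n^p(T-t)\big)^{\frac1{p+1}}.
$$
\end{definition}

If $K_0$ is smooth and uniformly convex, $K(\cdot)$ is the classical solution of \eqref{flow}. The main result of the paper reads as follows.

\begin{theorem}[\textbf{Round points}]\label{thm:main}
There is $p_0=p_0(n)$ such that, for every $p\ge p_0$, the minimizing movement starting from any convex body shrinks to a round point.
\end{theorem}

It is deduced from three statements. The first one reduces matters to classical solutions.

\begin{theorem}[\textbf{Eventual smoothness}]\label{thm:smooth}
Let $p\ge1$ and let $K_0$ be a convex body. There is $t_0<T$ such that, on $[t_0,T)$, $K(\cdot)$ is a smooth uniformly convex solution of \eqref{flow}.
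\end{theorem}

The second one concerns the isoperimetric ratio.

\begin{theorem}[\textbf{Decrease of the isoperimetric ratio}]\label{thm:iso}
There is $c_0=c_0(n)>0$ with the following property. If $p\ge1$ and $I(K_0)<e^{c_0p}$, then $t\mapsto I(K(t))$ is nonincreasing on $[0,T)$,
$$
I(K(t))-1=O\big(|K(t)|^{c_0}\big)\qquad\text{as }t\nearrow T,
$$
and $K(\cdot)$ shrinks to a round point.
\end{theorem}

The third one shows that, for large $p$, every evolution enters the range of Theorem \ref{thm:iso}. We denote by $\ell(K)$ the diameter and by $r(K)$ the inradius of $K$.

\begin{theorem}[\textbf{Bound on the eccentricity}]\label{thm:ecc}
There are $p_1$ and $C_0$, depending only on $n$, such that for every $p\ge p_1$ and every convex body $K_0$,
$$
\liminf_{t\nearrow T}\frac{\ell(K(t))}{r(K(t))}\le p^{C_0}.
$$
\end{theorem}

We add a few remarks on these statements.
\begin{itemize}
\item To our knowledge, Theorem \ref{thm:main} is the first answer to Problem \ref{prob} for any power when $n\ge3$, and for any $p>5$ when $n=2$. We have not computed $p_0$. The problem remains open for $1<p<p_0$ if $n\ge3$, and for $5<p<p_0$ if $n=2$.
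\item The assumption of Theorem \ref{thm:iso} involves no curvature, allows polytopes, and weakens as $p$ grows.
\item Theorem \ref{thm:iso} alone cannot give Theorem \ref{thm:main}. For a unit cylinder of length $C(\frac n{n-1})^p$ closed by two half-balls, with $C$ large, the derivative of $I$ computed in \eqref{dI} is positive.
\item For $p>1$ flat sides persist for some time \cite{AMZ}, so one cannot take $t_0$ arbitrarily small in Theorem \ref{thm:smooth}.
\end{itemize}

The use of the isoperimetric ratio in place of pinching goes back to Gage \cite{Gage} for curves. Sinestrari \cite{Sin} used it for the volume preserving version of \eqref{flow}, where its monotonicity is a consequence of the constraint. For \eqref{flow} itself, Schulze \cite{Sch08} found a monotone isoperimetric difference, which is not scale invariant. Our proof of Theorem \ref{thm:iso} combines \eqref{competitor} with the Heintze--Karcher argument in the form of \cite{MR} and, near the ball, with expansions in the manner of Fuglede \cite{Fug}. Theorem \ref{thm:smooth} uses the reflection method of Chow and Gulliver \cite{CG}.

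Theorem \ref{thm:ecc} expresses the instability of shrinking cylinders. We study $\lambda_1/H^p$, where $\lambda_1$ is the least principal curvature; related quotients appear in \cite{Sch06,BCD}. A lower bound for this function would persist, and would eventually exclude elongated shapes, were it not for an error term which is large at the fast moving ends of the body. The new point is a localization that discards the ends and needs no lower bound on the speed.

Section \ref{sec:prel} collects the notation and the estimates for smooth flows. Theorems \ref{thm:smooth}, \ref{thm:iso} and \ref{thm:ecc} are proved in Sections \ref{sec:smooth}, \ref{sec:iso} and \ref{sec:ecc}, and are combined in Section \ref{sec:main}. A standard regularity estimate is deferred to the appendix.

\section{Notation and estimates for smooth flows}\label{sec:prel}

The letters $c,C$ denote positive constants depending only on $n$. The support function of a compact convex set $K$ is $h_K$. For a smooth convex body, $\nu$ is the outer unit normal, $A$ the second fundamental form, $\lambda_1\le\dots\le\lambda_n$ the principal curvatures, and $u:=x\cdot\nu$. Averages over $\partial K$ are written $\fint$. We refer to \cite{Schn} for the classical facts on convex bodies, among them Minkowski's identities
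\begin{equation}\label{minkowski}
\int_{\partial K}u=(n+1)|K|,\qquad\int_{\partial K}Hu=nP(K).
\end{equation}
By John's theorem, after a translation there is an ellipsoid $E$ centred at the origin with $E\subset K\subset(n+1)E$. If $a_0\le\dots\le a_n$ are its semiaxes, then $|K|$, $P(K)$, $\ell(K)$ and $r(K)$ are comparable to $a_0\cdots a_n$, $a_1\cdots a_n$, $a_n$ and $a_0$, respectively. Hence
\begin{equation}\label{Iecc}
c\,\frac{\ell(K)}{r(K)}\le I(K)\le C\Big(\frac{\ell(K)}{r(K)}\Big)^n.
\end{equation}
Together with Blaschke's selection theorem, this shows that a convex body of volume $\omega$ with $I$ close to $1$ is close to a unit ball in the Hausdorff distance.

We rely on the following two results.

\begin{theorem}[{\cite[Theorem 1.1]{Sch05}}]\label{thm:schulze}
Let $p\ge1$ and let $K_0$ be a smooth convex body with $H>0$. Then \eqref{flow} has a unique smooth solution on a finite maximal interval $[0,T)$. It is uniformly convex for $t>0$ and contracts to a point $x_T$ as $t\nearrow T$.
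\end{theorem}

\begin{theorem}[{\cite[Theorem 1.6]{BK}}]\label{thm:BK}
Every convex body $K_0$ has a unique minimizing movement $K(\cdot)$. It consists of convex sets, and it is the solution of Theorem \ref{thm:schulze} when $K_0$ is smooth and uniformly convex. If convex bodies $K_{0,i}$ converge to $K_0$ in the Hausdorff distance, their minimizing movements satisfy $|K_i(t)\Delta K(t)|\to0$ for all $t\ge0$.
\end{theorem}

By a \emph{smooth flow} we mean the solution of Theorem \ref{thm:schulze} with a uniformly convex initial body. Smooth flows preserve inclusions, and $\lambda K(\lambda^{-p-1}\,\cdot)$ is a smooth flow whenever $K(\cdot)$ is. A ball of radius $R$ vanishes after the time $R^{p+1}/((p+1)n^p)$.

We set $F:=H^p$, and write $F(t,\nu)$ for its value at the point of $\partial K(t)$ with normal $\nu$. The function $h(t,\nu):=h_{K(t)}(\nu)$ solves the parabolic equation
\begin{equation}\label{support}
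\partial_th=-F=-\big(\mathrm{tr}\,(\nabla^2h+h\,\mathrm{Id})^{-1}\big)^p\qquad\text{on }\Sn .
\end{equation}
Since $1/H$ is a concave function of the radii of curvature, the Harnack inequality of Andrews \cite[Theorem 5.6]{A94} applies. It states that
\begin{equation}\label{harnack}
t\mapsto t^{\frac p{p+1}}F(t,\nu)\quad\text{is nondecreasing for every }\nu\in\Sn .
\end{equation}

\begin{lemma}[\textbf{Speed and radii}]\label{lem:speed}
Let $K(\cdot)$ be a smooth flow, let $t\in[T/2,T)$, and put $\sigma:=T-t$ and $\ell:=\ell(K(t))$.
\begin{itemize}
\item[\rm(a)] $r(K(t))\le2n\,\sigma^{\frac1{p+1}}$ and $\ell\ge\sigma^{\frac1{p+1}}$.
\item[\rm(b)] If $t<t'<T$, then $\frac12(t'-t)F(t,\nu)\le h(t,\nu)-h(t',\nu)\le2(t'-t)F(t',\nu)$. Moreover,
$$
\sigma F(t,\nu)\le2\big(h(t,\nu)+h(t,-\nu)\big)\le2\ell .
$$
\item[\rm(c)] $K(t)=D+B_\varrho$ for a compact convex set $D$, where $\varrho:=(\sigma/2\ell)^{1/p}$.
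\item[\rm(d)] If $p\ge n$, then $|K(t)|\ge c\,\sigma^{\frac{n+1}{p+1}}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), compare with an inscribed ball and with a ball of radius $\ell$ containing $K(t)$.

By \eqref{harnack}, $F(s',\nu)\ge F(s,\nu)/2$ whenever $T/2\le s\le s'<T$. Integrating \eqref{support} gives the first part of (b). For the second part let $t'\to T$ and use $-x_T\cdot\nu\le h(t,-\nu)$.

By (b) we have $\lambda_n\le H\le1/\varrho$. All radii of curvature are therefore at least $\varrho$, so $h(t,\cdot)-\varrho$ is a support function. This is (c).

By (c), $K(t)$ contains the convex hull of two balls of radius $\varrho$ whose centres are $\ell-2\varrho$ apart. Thus $|K(t)|\ge c\,\ell\varrho^n\ge c\,\ell^{1-n/p}\sigma^{n/p}$, and (d) follows from (a).
\end{proof}

Next we parametrize $\partial K(t)$ so that points move in the normal direction, and we set
$$
\mu:=pH^{p-1},\qquad\Box:=\partial_t-\mu\Delta,\qquad\cA:=\Box-2\mu\,\nabla\log F\cdot\nabla .
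$$
The evolution equations (see \cite{Sch05}) are $\Box F=\mu|A|^2F$ and
\begin{equation}\label{evolA}
\Box A^i_j=\mu|A|^2A^i_j-(p-1)FA^i_kA^k_j+p(p-1)H^{p-2}\nabla^iH\nabla_jH .
\end{equation}
From the first of them, and from $\Delta|x|^2=2n-2Hu$, we get for any smooth function $\phi$
\begin{gather}
\Box(F\phi)=\mu|A|^2F\phi+F\cA\phi,\label{conj}\\
\cA\log F=\mu|A|^2-\mu|\nabla\log F|^2,\qquad\Box|x|^2=2(p-1)Fu-2n\mu .\label{aux}
\end{gather}

\begin{lemma}[\textbf{The least curvature}]\label{lem:least}
Let $K(\cdot)$ be a smooth flow and $Y:=\lambda_1/F$. Suppose that $\phi$ is $C^2$ in space and $C^1$ in time, that $\phi\le Y$ on a time interval $[t'',t']$ with $t''<t'$, and that $\phi=Y$ at a point of $\partial K(t')$. Then at that point
\begin{equation}\label{touch}
\cA\phi\ge-(p-1)F^2\phi^2 .
\end{equation}
In particular, for $0\le t<t'<T$,
\begin{equation}\label{global}
\max_{\partial K(t')}\frac1Y\le\max_{\partial K(t)}\frac1Y+p\int_t^{t'}\max_{\partial K(s)}F^2\,ds .
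\end{equation}
\end{lemma}

\begin{proof}
Take a unit eigenvector $e$ for $\lambda_1$ at the touching point. Extend it by parallel transport along the geodesics issuing from that point, and then in time as a unit field. The function $A(e,e)-F\phi$ is nonnegative up to time $t'$ and vanishes at the point. Hence there $\Box(F\phi)\ge\Box(A(e,e))$, and by \eqref{evolA} the right-hand side is at least $\mu|A|^2\lambda_1-(p-1)F\lambda_1^2$. Since $\lambda_1=F\phi$ at the point, \eqref{conj} gives \eqref{touch}.

Now let $Z(t')$ be the right-hand side of \eqref{global} plus a positive constant, and let $\phi:=1/Z$. Then $\phi<Y$ at time $t$, and $\cA\phi=-p(\max F^2)\phi^2$. So \eqref{touch} excludes a first touching time, and \eqref{global} follows.
\end{proof}

\section{Arbitrary convex bodies: proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

We may assume that the origin is interior to $K_0$. Choose smooth uniformly convex bodies $K_{0,i}\to K_0$, and let $K_i(\cdot)$ be their smooth flows, with extinction times $T_i$. Given $\eps>0$, for large $i,j$ we have $K_{0,i}\subset(1+\eps)K_{0,j}$, and so $T_i\le(1+\eps)^{p+1}T_j$. Thus $T_i$ converges to some $T\in(0,+\infty)$.

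For $t<T$, Lemma \ref{lem:speed}(c), applied at a time between $\max\{t,T/2\}$ and $T$, shows that $K_i(t)$ contains a ball of fixed radius for all large $i$. By Theorem \ref{thm:BK} we obtain
\begin{equation}\label{hausdorff}
K_i(t)\to K(t)\quad\text{in the Hausdorff distance, for all }t\in[0,T).
\end{equation}
The bodies $K(t)$ are nested, and $|K(t)|\to0$ as $t\nearrow T$ by Lemma \ref{lem:speed}(a). In particular $T$ is the extinction time of $K(\cdot)$. Let $h_i$ and $h$ be the support functions of $K_i(\cdot)$ and $K(\cdot)$.

\smallskip
{\it Step 1: reflections.} Put $t_1:=3T/4$. By Lemma \ref{lem:speed}(c) there is $\varrho>0$ such that $K_i(t_1)=D_i+B_\varrho$ for large $i$. Passing to the limit, $K(t_1)=D+B_\varrho$ with $D_i\to D$. For $e\in\Sn$ write $\nu^e:=\nu-2(\nu\cdot e)e$. We claim that, if $s>h_D(e)$ and $t\in[t_1,T)$, then
\begin{equation}\label{reflect}
h(t,\nu)\le h(t,\nu^e)+2s\,\nu\cdot e\qquad\text{whenever }\nu\cdot e\ge0 .
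\end{equation}
It suffices to prove this for $h_i$ with $i$ so large that $s\ge h_{D_i}(e)$. At time $t_1$ it holds because $x\cdot\nu=x\cdot\nu^e+2(x\cdot e)(\nu\cdot e)$ for all $x\in D_i$. The right-hand side is the support function of the mirror image of $K_i(t)$ in the hyperplane $\{x\cdot e=s\}$. So both sides solve \eqref{support}, and they agree where $\nu\cdot e=0$. The comparison principle on the hemisphere proves the claim.

\smallskip
{\it Step 2: there is $t_2\in(t_1,T)$ such that $K(t_2)$ lies in the interior of $K(t_1)$.} Otherwise, by compactness, some $x\in\partial K(t_1)$ belongs to $K(t)$ for all $t<T$. If $\nu_0$ is an outer normal to $K(t_1)$ at $x$, then $x\cdot\nu_0=h_D(\nu_0)+\varrho$. Hence $x\cdot e\ge h_D(e)+\varrho/2$ for all $e$ in a neighbourhood of $\nu_0$.

For such $e$ and for $0<\theta<\varrho/2$, put $x':=x-2\theta e$ and $s:=x\cdot e-\theta$. If $\nu\cdot e\ge0$ and $t\in[t_1,T)$, then by \eqref{reflect}
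$$
x'\cdot\nu\le x\cdot\nu\le h(t,\nu),\qquad x'\cdot\nu^e=x\cdot\nu-2s\,\nu\cdot e\le h(t,\nu^e).
$$
Thus $x'\in K(t)$. The points $x'$ fill an open set independent of $t$, which contradicts $|K(t)|\to0$.

\smallskip
{\it Step 3: smoothness.} By Step 2 and \eqref{hausdorff}, there is $\delta>0$ such that $h_i(t_1,\cdot)-h_i(t_2,\cdot)\ge\delta$ for large $i$. Fix $t_3\in(t_2,T)$. By Lemma \ref{lem:speed}(b), the mean curvature of $K_i(t)$ is bounded above and away from zero, uniformly in large $i$ and $t\in[t_2,t_3]$. By Lemma \ref{lem:reg}, $K(\cdot)$ is then a smooth solution of \eqref{flow} with $H>0$ on $(t_2,T)$. It is uniformly convex by Theorem \ref{thm:schulze}, and any $t_0\in(t_2,T)$ has the required property. \qed

\section{The isoperimetric ratio: proof of Theorem \ref{thm:iso}}\label{sec:iso}

For a smooth convex body $K$ with $H>0$ set
$$
H_0:=\frac{nP(K)}{(n+1)|K|},\qquad\Lambda_p:=\frac{\int_{\partial K}H^{p+1}}{\int_{\partial K}H^p}.
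$$
By \eqref{minkowski},
\begin{equation}\label{mean}
\int_{\partial K}(H-H_0)\,u=0 .
\end{equation}
By H\"older's inequality, $\Lambda_p$ is nondecreasing in $p$ and $\fint H^{p+1}\le\Lambda_p^{p+1}$. Along a smooth flow, $\frac d{dt}|K|=-\int H^p$ and $\frac d{dt}P(K)=-\int H^{p+1}$. Therefore
\begin{equation}\label{dI}
\frac d{dt}\log I=n\Big(\frac{\Lambda_p}{H_0}-1\Big)\frac d{dt}\log|K| .
\end{equation}
Our task is to bound the scale invariant ratio $\Lambda_p/H_0$ from below.

\begin{lemma}[\textbf{Bodies far from a ball}]\label{lem:far}
For every $\eta>0$ there is $\eps=\eps(n,\eta)\in(0,1)$ such that
$$
\alpha\le\eps,\qquad\Big(\frac{\ell(K)}{r(K)}\Big)^\alpha\le1+\eps,\qquad\Lambda_p\le(1+\eps)H_0
$$
together imply $1-1/I(K)\le2\eta$.
\end{lemma}

\begin{proof}
Scale $K$ so that $H_0=n$, that is, $P(K)=(n+1)|K|$. Put the origin at the centre of a largest inscribed ball, and write $r=r(K)$, $\ell=\ell(K)$. Then $r\le u\le\ell$ and $\fint u=1$, so $r\le1$ and $u^\alpha\le1+\eps$. Since $|K|\le rP(K)$ for convex bodies, we also have $r\ge1/(n+1)$.

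\smallskip
{\it Step 1: the mean curvature is almost constant.} Let $S:=\{H\ge n\}$, and use the competitor $\phi:=\Lambda_p^p\,u\chi_S$ in \eqref{competitor}. After division by $\Lambda_p^pP(K)$ we find
$$
\fint Hu\chi_S\le\Lambda_p\Big(\fint u^{1+\alpha}\chi_S+\alpha\Big)\le n(1+\eps)^2\fint u\chi_S+2n\eps .
$$
Hence $\fint(H-n)^+u\le C\eps$. By \eqref{mean} the negative part has the same average. As $u\ge1/(n+1)$, we conclude that
\begin{equation}\label{almostCMC}
\fint|H-n|\le C\eps .
\end{equation}

\smallskip
{\it Step 2: the Gauss curvature is large on average.} For $\lambda\in[0,+\infty)^n$ define
$$
q(\lambda):=\int_0^1\prod_{i=1}^n(1-t\lambda_i)^+\,dt .
$$
Every point of $K$ can be written as $x-t\nu(x)$, where $x$ is a nearest boundary point, $0\le t\le r\le1$ and $t\lambda_n(x)\le1$. The area formula thus gives
\begin{equation}\label{HK}
\fint q(\lambda_1,\dots,\lambda_n)\ge\frac{|K|}{P(K)}=\frac1{n+1}.
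\end{equation}
On the simplex $\{\lambda_i\ge0,\ \sum\lambda_i=n\}$, the inequality of arithmetic and geometric means shows that $q\le1/(n+1)$, with equality only at $(1,\dots,1)$. By compactness there is $M=M(n,\eta)$ such that, on the simplex,
$$
1-\prod\lambda_i\le\eta+M\Big(\frac1{n+1}-q(\lambda)\Big).
$$
Apply this to $\tilde\lambda:=n\lambda/H$, where $\lambda$ is the vector of principal curvatures at a point. We have $|q(\lambda)-q(\tilde\lambda)|\le\sum|\lambda_i-\tilde\lambda_i|=|H-n|$. Since $\prod\tilde\lambda_i\le1$, Bernoulli's inequality gives $\prod\lambda_i\ge\prod\tilde\lambda_i-|H-n|$. Averaging and using \eqref{almostCMC} and \eqref{HK}, we obtain
$$
1-\fint\prod\lambda_i\le\eta+C(M+1)\eps .
$$
Finally, the total Gauss curvature equals $(n+1)\omega$, and in our normalization $I(K)=P(K)/((n+1)\omega)$. So $\fint\prod\lambda_i=1/I(K)$, and it suffices to take $\eps$ small.
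\end{proof}

\begin{lemma}[\textbf{Bodies near a ball}]\label{lem:near}
There is $\eta_0=\eta_0(n)>0$ such that $I(K)\le1+\eta_0$ implies $\Lambda_1/H_0-1\ge c\,(I(K)-1)$.
\end{lemma}

\begin{proof}
Normalize $K$ to have volume $\omega$ and barycentre $0$, and write $\partial K=\{e^{\varphi(\theta)}\theta:\theta\in\Sn\}$. With $W:=\sqrt{1+|\nabla\varphi|^2}$, the area element is $e^{n\varphi}W\,d\theta$, and
\begin{equation}\label{radial}
u=\frac{e^\varphi}W,\qquad e^\varphi H=\frac nW-\mathrm{div}\frac{\nabla\varphi}W .
\end{equation}
Let $\eta>0$ be a small dimensional constant. If $\eta_0$ is small, $K$ is close to $B_1$ in the Hausdorff distance. Then $u$ and $e^\varphi$ are close to $1$, so by \eqref{radial} we may assume $|\varphi|+|\nabla\varphi|\le\eta$. Write $\|\cdot\|$ for the norm of $L^2(\Sn)$, and put $d:=\|\nabla\varphi\|$ and $m:=\sqrt{2(n+1)}$.

The normalization says that $\int(e^{(n+1)\varphi}-1)\,d\theta=0$ and $\int e^{(n+2)\varphi}\theta\,d\theta=0$. Hence the projection of $\varphi$ on the spherical harmonics of degree $0$ and $1$ has norm at most $C\|\varphi\|^2\le C\eta\|\varphi\|$. The next eigenvalue of $-\Delta$ is $m^2$, so
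\begin{equation}\label{poincare}
\|\varphi\|\le(1+C\eta)\frac dm .
\end{equation}
Expanding the area element and using \eqref{radial} we deduce
\begin{equation}\label{expand}
0\le I(K)-1\le Cd^2,\qquad0\le H_0-n\le Cd^2,\qquad\|u-1\|\le(1+C\eta)\frac dm .
\end{equation}
If $d=0$ there is nothing to prove. Otherwise, an integration by parts gives
$$
\int_{\Sn}(H-H_0)e^\varphi\varphi=\int_{\Sn}\Big(\frac{|\nabla\varphi|^2+n\varphi}W-H_0e^\varphi\varphi\Big)\ge d^2-n\|\varphi\|^2-C\eta d^2\ge(1-C\eta)\frac{n+2}{m^2}d^2 .
$$
By the Cauchy--Schwarz inequality and \eqref{poincare}, it follows that $\|H-H_0\|\ge(1-C\eta)(n+2)d/m$. With \eqref{expand} this yields
$$
H_0\|u-1\|\le(1+C\eta)\frac n{n+2}\,\|H-H_0\| .
$$
The area element lies between $1-C\eta$ and $1+C\eta$. So, by \eqref{mean}, for $\eta$ small
$$
\int_{\partial K}H(H-H_0)=\int_{\partial K}(H-H_0)^2+H_0\int_{\partial K}(H-H_0)(1-u)\ge c\|H-H_0\|^2\ge c\,d^2 .
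$$
The left-hand side equals $(\Lambda_1-H_0)\int_{\partial K}H$, and $\int_{\partial K}H\le C$ by \eqref{radial}. The assertion now follows from \eqref{expand}.
\end{proof}

\begin{proposition}[\textbf{Gage-type inequality}]\label{prop:gage}
There is $c_0=c_0(n)>0$ such that, for every $p\ge1$ and every smooth convex body with $H>0$ and $I(K)<e^{c_0p}$,
$$
\frac{\Lambda_p}{H_0}-1\ge c_0\min\{I(K)-1,1\}.
$$
\end{proposition}

\begin{proof}
Choose $\eta$ with $1/(1-2\eta)=1+\eta_0$, and let $\eps$ be given by Lemma \ref{lem:far}. By \eqref{Iecc} we can fix $p_2\ge1/\eps$ and then $c_0\le\eps$ so that $p\ge p_2$ and $I<e^{c_0p}$ imply $(\ell/r)^\alpha\le1+\eps$. We also require that $e^{c_0p_2}\le1+\eta_0$ and that $c_0$ not exceed the constant of Lemma \ref{lem:near}.

If $I(K)\le1+\eta_0$, we use Lemma \ref{lem:near} and $\Lambda_p\ge\Lambda_1$. If $I(K)>1+\eta_0$, then $p>p_2$, and Lemma \ref{lem:far} forces $\Lambda_p>(1+\eps)H_0$.
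\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Suppose first that $K(\cdot)$ is a smooth flow.

\smallskip
{\it Step 1: decay of the ratio.} Put $J:=\log I(K(t))$ and $s:=-\log|K(t)|$. By \eqref{dI} and Proposition \ref{prop:gage}, $dJ/ds\le-c_0\min\{J,1\}$ as long as $J<c_0p$. Hence this holds on all of $[0,T)$. Since $s\to+\infty$, $J$ is nonincreasing and $J=O(e^{-c_0s})$.

\smallskip
{\it Step 2: Hausdorff convergence.} As $I\to1$, there are $z$, $r_-$ and $r_+$, depending on $t$, such that $B_{r_-}(z)\subset K(t)\subset B_{r_+}(z)$ and $r_+/r_-\to1$. Comparison of extinction times gives $r_-\le R(t)\le r_+$. When the inner ball vanishes, the outer one has radius $(r_+^{p+1}-r_-^{p+1})^{1/(p+1)}=o(R(t))$, and it still contains $x_T$. Taking $x_T$ as the origin, we obtain $h(t,\cdot)/R(t)\to1$ uniformly.

\smallskip
{\it Step 3: smooth convergence.} Let $\sigma=T-t$ be small. Lemma \ref{lem:speed}(b) gives
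$$
\frac{h(t-\sigma,\nu)-h(t,\nu)}{2\sigma}\le F(t,\nu)\le\frac{2\big(h(t,\nu)+h(t,-\nu)\big)}\sigma .
$$
By Step 2, $R(t)H$ is therefore bounded above and away from zero as $t\nearrow T$. Now apply Lemma \ref{lem:reg} to the flow on $[t-\sigma,t]$, rescaled by the factor $1/R(t)$. All derivatives of the radial function of $K(t)/R(t)$ are bounded uniformly in $t$, so the convergence of Step 2 holds in $C^\infty$.

\smallskip
For a general $K_0$, the approximating flows of Section \ref{sec:smooth} satisfy the assumption for large $i$. By \eqref{hausdorff}, $I(K(t))$ is nonincreasing. The other assertions follow from the smooth case, starting at the time $t_0$ of Theorem \ref{thm:smooth}.
\end{proof}

\section{Elongated bodies: proof of Theorem \ref{thm:ecc}}\label{sec:ecc}

By Theorem \ref{thm:smooth} we may assume that $K(\cdot)$ is a smooth flow. In this section $p$ is larger than a dimensional constant, which will be increased finitely many times. In particular
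$$
\beta:=\frac{n+2}{p+1}\le\frac14 .
$$
We first select times before which the body has been shrinking slowly. If at such a time two consecutive axes were of very different lengths, the middle part of the body would contain a point where $Y=\lambda_1/F$ is small. A localized maximum principle will show that there is no such point.

\subsection{Choice of the times}
By Lemma \ref{lem:speed}(d), $(T-t)^{-\beta}|K(t)|\to+\infty$ as $t\nearrow T$. So there are times $t_*$, arbitrarily close to $T$, at which this function equals its maximum over $[T/2,t_*]$. We bound $\ell/r$ at each such time that is close enough to $T$.

Put $\rho:=(T-t_*)^{1/(p+1)}$ and
$$
K_\sigma:=\frac{K(T-\rho^{p+1}\sigma)-z}\rho,\qquad0<\sigma\le\sigma_*:=\frac T{2\rho^{p+1}} .
$$
This is a piece of a smooth flow, labelled by the time $\sigma$ left before extinction. Thus $\partial_t=-\partial_\sigma$, and Lemma \ref{lem:speed} applies for all $\sigma\le\sigma_*$. From now on, geometric quantities refer to $K_\sigma$.

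Choose $z$ so that $E\subset K_1\subset(n+1)E$ for an ellipsoid $E$ centred at the origin. Let $a_0\le\dots\le a_n$ be its semiaxes and $e_0,\dots,e_n$ their directions. By the choice of $t_*$, $|K_\sigma|\le\sigma^\beta|K_1|\le C\sigma^\beta|E|$ for $\sigma\ge1$. On the other hand, the convex hull of $E$ and of a point of $\partial(sE)$ has volume at least $cs|E|$. Consequently
\begin{equation}\label{tame}
E\subset K_\sigma\subset C\sigma^\beta E\qquad\text{for }1\le\sigma\le\sigma_* .
\end{equation}

Set
$$
\Gamma:=\frac{a_n}{a_0},\qquad\Theta:=p\,\Gamma^{1/p},\qquad\sigma_1:=\Theta^{2p},\qquad\sigma_2:=\Theta^{5p}.
$$
We write $X\lesssim X'$ if $X\le\Theta^CX'$ with $C$ depending only on $n$. Since $\Theta\ge p$, this notation absorbs dimensional constants and fixed powers of $p$. Note that $\Gamma\le\Theta^p$, and that
\begin{equation}\label{harmless}
\sigma^\beta\lesssim1,\qquad\sigma^{1/p}\lesssim1,\qquad\log\sigma\lesssim1\qquad\text{for }1\le\sigma\le\sigma_2 .
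\end{equation}
Lemma \ref{lem:speed}(a),(c), applied to $K_1$, gives $a_0\le2n$, $a_n\ge c$ and $a_0\ge c\,a_n^{-1/p}$. Hence
\begin{equation}\label{axes}
a_n\le2n\Gamma,\qquad1\lesssim a_0\le2n,\qquad\Gamma\le Ca_n^2 .
\end{equation}

Since $a_n\le\ell(K(0))/\rho$, the number $\sigma_2=p^{5p}\Gamma^5$ is at most $\rho^{-10}$ times a constant independent of $t_*$. By contrast, $\sigma_*$ is a fixed multiple of $\rho^{-p-1}$. Also, by scaling, the maximum of $1/Y$ on $\partial K_{\sigma_*}$ is a fixed multiple of $\rho^{p-1}$. So, if $p>11$ and $t_*$ is close enough to $T$,
\begin{equation}\label{late}
\sigma_2\le\sigma_*,\qquad\max_{\partial K_{\sigma_*}}\frac1Y\le\frac1{\sigma_2}.
\end{equation}
No other information on the initial body will be used.

We shall prove that
\begin{equation}\label{goal}
a_j\lesssim a_{j-1}\qquad\text{for }j=1,\dots,n .
\end{equation}
Fix $j$ and put
$$
L:=\frac{a_j}2,\qquad b:=a_{j-1},\qquad G:=2\max_{x\in K_{\sigma_1}}|x\cdot e_0| .
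$$
By \eqref{tame}--\eqref{axes} we have $G\lesssim1\lesssim b$. We may therefore assume that
\begin{equation}\label{Llarge}
L\ge\max\{1,b,4G\},
\end{equation}
because otherwise \eqref{goal} already holds for this $j$.

\subsection{Bounds on the speed}
By Lemma \ref{lem:speed}(b), \eqref{tame} and \eqref{axes},
\begin{equation}\label{Fglobal}
F\le C\,\Gamma\sigma^{\beta-1}\qquad\text{on }\partial K_\sigma,\quad1\le\sigma\le\sigma_* .
\end{equation}
We insert this in \eqref{global}, between the labels $\sigma_*$ and $\sigma_2$, and use \eqref{late}. The result is
\begin{equation}\label{Yinitial}
\max_{\partial K_{\sigma_2}}\frac1Y\le\frac1{\sigma_2}+Cp\,\Gamma^2\sigma_2^{2\beta-1}\lesssim\frac{\Gamma^2}{\sigma_2}\le\Theta^{-3p}.
\end{equation}

In the ball $B_L$ there is a better bound than \eqref{Fglobal}. Let $1\le\sigma\le\sigma_2$, let $x\in\partial K_\sigma\cap B_L$, and let $\nu$ be the normal at $x$. Split vectors as $x=x'+x''$, with $x'$ in the span of $e_0,\dots,e_{j-1}$ and $x''$ in the span of $e_j,\dots,e_n$. By \eqref{tame} we have $|x'|\lesssim b$ and $u=x\cdot\nu\ge h_E(\nu)\ge2L|\nu''|$. Thus
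$$
u\le|x'|+L|\nu''|\le|x'|+\frac u2,
$$
so that $u\lesssim b$. Again by \eqref{tame}, the width of $K_\sigma$ in the direction $\nu$ is $\lesssim h_E(\nu)\le u$. Lemma \ref{lem:speed}(b) now gives the first of the estimates
\begin{equation}\label{Flocal}
F\lesssim\frac b\sigma,\qquad H\lesssim1,\qquad\mu\lesssim\frac b\sigma\qquad\text{on }\partial K_\sigma\cap B_L,\quad1\le\sigma\le\sigma_2 .
\end{equation}
The other two follow from $H=F^{1/p}$ and $\mu=pF^{1-1/p}$, together with $1\lesssim b\le2n\Gamma$ and \eqref{harmless}.

\subsection{A point which moves and is almost flat}

\begin{lemma}\label{lem:point}
There are $\bar\sigma\in(1,\sigma_1)$ and $\bar x\in\partial K_{\bar\sigma}\cap B_{L/2}$ such that, at $\bar x$,
$$
Y\lesssim\frac{\bar\sigma}{L^2},\qquad\frac1F\lesssim\bar\sigma .
$$
\end{lemma}

\begin{proof}
{\it Step 1: the body was thicker at the label $\sigma_1$.} By \eqref{tame}, $\ell(K_{\sigma_1})\le C\Gamma\sigma_1^{1/4}$. So the radius $\varrho$ given by Lemma \ref{lem:speed}(c) for $K_{\sigma_1}$ satisfies $\varrho^p\ge c\,\Theta^p/\Gamma=c\,p^p$. Hence $\varrho\ge p/2$ for large $p$.

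The origin belongs to a ball $B_\varrho(w)\subset K_{\sigma_1}$. One of the two points $w\pm\varrho e_0$, say $x^*$, satisfies $|x^*\cdot e_0|\ge\varrho\ge|x^*|/2$. Let $e:=x^*/|x^*|$, so that $|e\cdot e_0|\ge1/2$. For $|y|\le a_n$ and $1\le\sigma\le\sigma_1$ define
$$
g(y,\sigma):=\max\{s\ge0:\ se+ye_n\in K_\sigma\}.
$$
The function $g$ is concave in $y$, and $0\le g\le G$. It is smooth for $|y|<a_n$, since then $ye_n$ is an interior point of $K_\sigma$. We have $g(0,1)\le2(n+1)a_0\le C$ and $g(0,\sigma_1)\ge|x^*|\ge p/2$. By concavity, $g(y,\sigma_1)\ge p/4$ for $|y|\le a_n/2$.

\smallskip
{\it Step 2: choice of the point.} Consider the Lipschitz function
$$
m(\sigma):=\min_{|y|\le L/4}\Big(g(y,\sigma)+\frac{32G}{L^2}y^2\Big).
$$
The minimum is never attained at $y=\pm L/4$, because $0\le g\le G$. By Step 1, $m(\sigma_1)-m(1)\ge p/4-C\ge1$. Hence $m$ has a point of differentiability $\bar\sigma\in(1,\sigma_1)$ with $\bar\sigma m'(\bar\sigma)\ge1/\log\sigma_1$. Let $\bar y$ be a minimizer for $m(\bar\sigma)$. At $(\bar y,\bar\sigma)$ we then have
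\begin{equation}\label{gder}
\partial_\sigma g=m'(\bar\sigma)\ge\frac1{\bar\sigma\log\sigma_1},\qquad-\partial_y^2g\le\frac{64G}{L^2}.
\end{equation}
Put $\bar x:=g(\bar y,\bar\sigma)e+\bar ye_n$. By \eqref{Llarge}, $|\bar x|\le G+L/4\le L/2$.

\smallskip
{\it Step 3: the estimates.} Let $\nu$ be the normal at $\bar x$. The tangent vector $\xi:=e_n+(\partial_yg)e$ satisfies $|\xi|\ge\sqrt{1-(e\cdot e_n)^2}\ge1/2$. Moreover,
$$
F=(\partial_\sigma g)\,e\cdot\nu,\qquad A(\xi,\xi)=-(\partial_y^2g)\,e\cdot\nu .
$$
Therefore $Y\le-4\,\partial_y^2g/\partial_\sigma g$, and the first estimate follows from \eqref{gder} and \eqref{harmless}.

Next, $\bar x\cdot\nu\ge h_E(\nu)\ge\max\{a_0,a_n|e_n\cdot\nu|\}$ and $|\bar y|\le a_n/2$. So $g\,e\cdot\nu\ge\frac12\bar x\cdot\nu\ge a_0/2$, and thus $1\lesssim e\cdot\nu$. Together with \eqref{gder}, this gives the second estimate.
\end{proof}

\subsection{The localized maximum principle}
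Let $\eps$ be four times the value of $Y$ at $(\bar x,\bar\sigma)$. Let $\bar F$ be the maximum of $F$ over all $\partial K_\sigma$ with $\bar\sigma\le\sigma\le\sigma_2$. By Lemma \ref{lem:point} and \eqref{Fglobal},
\begin{equation}\label{eps}
\eps\lesssim\frac{\bar\sigma}{L^2},\qquad\bar F\lesssim\frac\Gamma{\bar\sigma}.
\end{equation}
With $M>0$ to be chosen, define on $\partial K_\sigma$, for $\bar\sigma\le\sigma\le\sigma_2$,
$$
\psi:=1-\frac{|x|^2}{L^2}+\frac1L\log\frac F{\bar F}-\frac{Mb}L\log\frac{\sigma_2}\sigma .
$$
The term containing $\log F$ serves to absorb the drift of $\cA$, on which we have no bound. Observe that $\psi\le1$, and that $\psi>0$ only inside $B_L$.

\begin{lemma}\label{lem:local}
There is $M\lesssim1$ such that $Y>\eps\psi$ on $\partial K_\sigma$ for all $\sigma\in[\bar\sigma,\sigma_2]$.
\end{lemma}

\begin{proof}
By \eqref{eps} and \eqref{Llarge}, $\eps\lesssim\sigma_1=\Theta^{2p}$. So \eqref{Yinitial} gives $\eps/Y\le\Theta^{C-p}<1$ on $\partial K_{\sigma_2}$ for large $p$. The inequality thus holds at the earliest time, which corresponds to $\sigma=\sigma_2$.

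Suppose that $Y=\eps\psi$ at some point for a first later time. There $0<\psi\le1$ and $|x|<L$, so \eqref{Flocal} applies. By \eqref{touch},
\begin{equation}\label{lower}
\cA\psi\ge-p\,\eps F^2 .
\end{equation}
On the other hand $u\ge0$, $|A|\le H$, $|\nabla|x|^2|\le2L$ and $L\ge1$. With $\zeta:=|\nabla\log F|$, the identities \eqref{aux} give
$$
\cA\psi\le\frac{2n\mu}{L^2}+\frac{4\mu\zeta}L+\frac\mu L\big(H^2-\zeta^2\big)-\frac{Mb}{L\sigma}\le\frac\mu L\big(2n+4+H^2\big)-\frac{Mb}{L\sigma}.
$$
We combine this with \eqref{lower}, and then use \eqref{Flocal}, \eqref{eps}, $\bar\sigma\le\sigma$ and $b\le L$. We obtain
$$
\frac{Mb}{L\sigma}\le\frac\mu L\big(2n+4+H^2\big)+p\,\eps F^2\lesssim\frac b{L\sigma}+\frac{\bar\sigma\,b^2}{L^2\sigma^2}\le\frac{2b}{L\sigma}.
$$
Hence $M\le\Theta^{C_1}$, where $C_1$ depends only on $n$ and not on $M$. The choice $M:=2\Theta^{C_1}$ excludes a touching point.
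\end{proof}

\subsection{Conclusion}
At $(\bar x,\bar\sigma)$ we have $Y=\eps/4$, so Lemma \ref{lem:local} gives $\psi<1/4$ there. At the same point $|\bar x|\le L/2$, and $\bar F/F\lesssim\Gamma$ by Lemma \ref{lem:point} and \eqref{eps}. As $\log\Gamma\le\log\sigma_2\lesssim1\lesssim b$, we find
$$
\frac12<\frac1L\log\frac{\bar F}F+\frac{Mb}L\log\sigma_2\lesssim\frac bL .
$$
This proves \eqref{goal}. Multiplying over $j=1,\dots,n$ gives
$$
\Gamma\le\Theta^{C_2}=p^{C_2}\,\Gamma^{C_2/p}
$$
with $C_2=C_2(n)$. If $p\ge2C_2$, it follows that $\Gamma\le p^{2C_2}$. Since $\ell(K(t_*))/r(K(t_*))\le2(n+1)\Gamma$, and $t_*$ can be taken arbitrarily close to $T$, Theorem \ref{thm:ecc} is proved. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $C$ be the constant in \eqref{Iecc}. Choose $p_0\ge p_1$ so that $C(2p^{C_0})^n<e^{c_0p}$ for all $p\ge p_0$. Given such a $p$ and a convex body $K_0$, let $t_0$ be as in Theorem \ref{thm:smooth}. By Theorem \ref{thm:ecc} and \eqref{Iecc}, there is $t_*\in(t_0,T)$ with $I(K(t_*))<e^{c_0p}$. Theorem \ref{thm:iso} applies to the smooth flow $K(t_*+\cdot)$, which therefore shrinks to a round point. \qed

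\appendix
\section{Interior estimates}

The following estimate is standard; see \cite{Kry} for the linear theory.

\begin{lemma}\label{lem:reg}
Let $K(t)$, $t\in[t_1,t_2]$, be a smooth convex solution of \eqref{flow}. Suppose that $B_{1/M}(z)\subset K(t)\subset B_M(z)$ and $1/M\le H\le M$ on this interval. Then, for $t\in[t_1+1/M,t_2]$, every space-time derivative of the radial function of $K(t)$ about $z$ is bounded in terms of $n$, $p$, $M$ and its order.
\end{lemma}

\begin{proof}
Write the radial function as $e^\varphi$. It solves $\partial_t\varphi=-e^{-\varphi}WH^p$, with $W$ and $H$ as in \eqref{radial}. The inclusions and convexity bound $\varphi$ and $\nabla\varphi$, and $|A|\le H\le M$ then bounds $\nabla^2\varphi$ and $\partial_t\varphi$.

In the radial parametrization, $\Box F=\mu|A|^2F$ is therefore a uniformly parabolic linear equation for $F$ with bounded coefficients. By the Krylov--Safonov theorem, $F$, and hence $H$, satisfies an interior H\"older estimate. The elliptic Schauder estimate for \eqref{radial} at fixed time then bounds $\varphi(\cdot,t)$ in $C^{2,\gamma}$ for some $\gamma>0$. By interpolation with the bound on $\partial_t\varphi$, the derivatives $\nabla\varphi$ and $\nabla^2\varphi$ are H\"older continuous in time as well. The remaining bounds follow by differentiating the equation and applying the parabolic Schauder estimates repeatedly.
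\end{proof}

\begin{thebibliography}{99}

\bibitem{ATW} F. Almgren, J. E. Taylor, L. Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993), 387--438.

\bibitem{A94} B. Andrews, \emph{Harnack inequalities for evolving hypersurfaces}, Math. Z. 217 (1994), 179--197.

\bibitem{A98} B. Andrews, \emph{Evolving convex curves}, Calc. Var. Partial Differential Equations 7 (1998), 315--371.

\bibitem{A99} B. Andrews, \emph{Gauss curvature flow: the fate of the rolling stones}, Invent. Math. 138 (1999), 151--161.

\bibitem{A10} B. Andrews, \emph{Moving surfaces by non-concave curvature functions}, Calc. Var. Partial Differential Equations 39 (2010), 649--657.

\bibitem{AGN} B. Andrews, P. Guan, L. Ni, \emph{Flow by powers of the Gauss curvature}, Adv. Math. 299 (2016), 174--201.

\bibitem{AM} B. Andrews, J. McCoy, \emph{Convex hypersurfaces with pinched principal curvatures and flow of convex hypersurfaces by high powers of curvature}, Trans. Amer. Math. Soc. 364 (2012), 3427--3447.

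\bibitem{AMZ} B. Andrews, J. McCoy, Y. Zheng, \emph{Contracting convex hypersurfaces by curvature}, Calc. Var. Partial Differential Equations 47 (2013), 611--665.

\bibitem{BK} G. Bellettini, Sh. Yu. Kholmatov, \emph{Minimizing movements for the generalized power mean curvature flow}, arXiv:2403.20244.

\bibitem{BCD} S. Brendle, K. Choi, P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017), 1--16.

\bibitem{CG} B. Chow, R. Gulliver, \emph{Aleksandrov reflection and nonlinear evolution equations, I: the $n$-sphere and $n$-ball}, Calc. Var. Partial Differential Equations 4 (1996), 249--264.

\bibitem{DGe} D. De Gennaro, \emph{Variational nonlinear and nonlocal curvature flows}, arXiv:2506.05951.

\bibitem{DG} E. De Giorgi, \emph{New problems on minimizing movements}, in: Boundary Value Problems for Partial Differential Equations and Applications, Masson, Paris, 1993, 81--98.

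\bibitem{Fug} B. Fuglede, \emph{Stability in the isoperimetric problem for convex or nearly spherical domains in $\R^n$}, Trans. Amer. Math. Soc. 314 (1989), 619--638.

\bibitem{Gage} M. Gage, \emph{An isoperimetric inequality with applications to curve shortening}, Duke Math. J. 50 (1983), 1225--1229.

\bibitem{GH} M. Gage, R. S. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986), 69--96.

\bibitem{GLM} S. Gao, H. Li, H. Ma, \emph{Uniqueness of closed self-similar solutions to $\sigma_k^\alpha$-curvature flow}, NoDEA Nonlinear Differential Equations Appl. 25 (2018), Paper No. 45.

\bibitem{Hui} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984), 237--266.

\bibitem{Kry} N. V. Krylov, \emph{Nonlinear Elliptic and Parabolic Equations of the Second Order}, Reidel, Dordrecht, 1987.

\bibitem{MR} S. Montiel, A. Ros, \emph{Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures}, in: Differential Geometry, Longman, Harlow, 1991, 279--296.

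\bibitem{Schn} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sch05} F. Schulze, \emph{Evolution of convex hypersurfaces by powers of the mean curvature}, Math. Z. 251 (2005), 721--733.

\bibitem{Sch06} F. Schulze, \emph{Convexity estimates for flows by powers of the mean curvature}, with an appendix by O. C. Schn\"urer and F. Schulze, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 5 (2006), 261--277.

\bibitem{Sch08} F. Schulze, \emph{Nonlinear evolution by mean curvature and isoperimetric inequalities}, J. Differential Geom. 79 (2008), 197--241.

\bibitem{Sin} C. Sinestrari, \emph{Convex hypersurfaces evolving by volume preserving curvature flows}, Calc. Var. Partial Differential Equations 54 (2015), 1985--1993.

\end{thebibliography}

\end{document}
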